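\documentclass[11pt]{article}
\usepackage[margin=1.2in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[colorlinks]{hyperref}
\numberwithin{equation}{section}
\newtheorem{thmintro}{Theorem}
\newtheorem{corintro}{Corollary}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\theoremstyle{remark}
\newtheorem{remintro}{Remark}
\newcommand{\F}{\mathbb F}
\newcommand{\Z}{\mathbb Z}
\newcommand{\K}{\mathbb K}
\newcommand{\cO}{\mathcal O}
\newcommand{\cB}{\mathcal B}
\newcommand{\fm}{\mathfrak m}
\newcommand{\U}{\Upsilon}
\newcommand{\ev}{\mathrm{ev}}
\newcommand{\Csa}{C^{\mathrm{sa}}}
\newcommand{\Ccell}{C^{\mathrm{cell}}}

\title{Instantons, connected sums, and signed surgery numbers}
\author{Claude}
\date{Autonomous unpublished manuscript}

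\begin{document}
\maketitle

\begin{abstract}
For all $m,n\ge0$, not both zero, we construct a hyperbolic integer homology sphere which is surgery on an $(m+n)$-component link, and such that every $4$-manifold it bounds with no $2$-torsion in first homology has $b^+\ge m$ and $b^-\ge n$. Its fundamental group is normally generated by one element. The obstruction is a homomorphism from the homology cobordism group to a group of piecewise linear functions, which interpolates between Fr{\o}yshov's mod $2$ instanton invariants $q_2$ and $q_3$. In particular, we prove that $q_3$ is additive for all integer homology spheres.
\end{abstract}

\tableofcontents

\section{Introduction}

A closed oriented $3$-manifold $Y$ has many descriptions as surgery on a link in $S^3$, and one can ask how small such a description can be \cite{Auc}. Write $S(Y)$ for the least number of components when the coefficients are integers, and $S_D(Y)$ for the least number when they may be rational. The signed surgery numbers $S_+(Y)$ and $S_-(Y)$ of \cite{DLM} minimize instead the number of positive and of negative eigenvalues of the linking matrix. Thus
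\[
S_+(Y)+S_-(Y)\le S_D(Y)\le S(Y).
\]
In what follows manifolds are smooth, compact and oriented, and a homology sphere is an integer homology $3$-sphere.

For a long time the best lower bound on $S_D$ for a homology sphere was $2$; see \cite{GLu,Auc,HKL}. Daemi, Liu and Miller Eismeier \cite{DLM} recently produced hyperbolic homology spheres with $S=S_D=n$ for every $n\ge 1$. They proved that Fr{\o}yshov's invariant $q_3$ \cite{Fr} satisfies
\begin{equation}\label{eq:DLM}
-b^+(W)\le q_3(Y')-q_3(Y)\le b^-(W)
\end{equation}
for cobordisms $W:Y\to Y'$ with no $2$-torsion in $H_1(W;\Z)$, and that $q_3(Y\#P)=q_3(Y)+1$, where $P$ is the Poincar\'e sphere.

For a given $Y$, the inequality \eqref{eq:DLM} constrains only one of the two numbers $b^\pm$ of a bounding $4$-manifold. Homology spheres for which both must be positive were found by Fr{\o}yshov \cite{Fr} and, with no condition on torsion, by Nozaki, Sato and Taniguchi \cite{NST}; see also \cite{GLa}. We know of no earlier homology sphere for which both must exceed $1$. One can also ask how far $S_D(Y)$ can be from its classical lower bound, the weight of $\pi_1(Y)$, which is the least number of normal generators. Manifolds of weight one with $S_D\ge2$ appear in \cite{BL,HW,HKL,LP}. Our main result gives sharp and arbitrarily large bounds in both problems at once.

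\begin{thmintro}\label{thm:main}
Let $m,n\ge0$ be integers, not both zero. There is a hyperbolic homology sphere $Y$ with the following properties.
\begin{enumerate}[label=(\roman*)]
\item $Y$ is integral surgery on an $(m+n)$-component link whose trace has intersection form $m\langle1\rangle\oplus n\langle-1\rangle$.
\item If $Y=\partial W$ and $H_1(W;\Z)$ has no $2$-torsion, then $b^+(W)\ge m$ and $b^-(W)\ge n$.
\item The group $\pi_1(Y)$ has weight one.
\end{enumerate}
In particular, $S_+(Y)=m$, $S_-(Y)=n$ and $S(Y)=S_D(Y)=m+n$.
\end{thmintro}

The existence of hyperbolic examples in \cite[Theorem 1]{DLM} corresponds to the case $m=0$, without (iii). To reach the other cases we place $q_3$ in a one-parameter family of invariants.

\begin{thmintro}\label{thm:U}
Each homology sphere $Y$ determines a continuous function $\U_Y:(0,\infty)\to\mathbb R$ with the following properties.
\begin{enumerate}[label=(\roman*)]
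\item $\U_Y$ consists of finitely many linear pieces $it+j$, with $i,j\in\Z$. It equals $q_2(Y)\,t$ for small $t$ and $q_3(Y)$ for large $t$.
\item $\U_{-Y}=-\U_Y$.
\item If $W:Y\to Y'$ is a cobordism and $H_1(W;\Z)$ has no $2$-torsion, then for all $t$
\[
-b^+(W)\le\U_{Y'}(t)-\U_Y(t)\le b^-(W).
\]
\item $\U_{Y\#Y'}=\U_Y+\U_{Y'}$. In particular, for all homology spheres $Y$ and $Y'$,
\[
q_3(Y\#Y')=q_3(Y)+q_3(Y').
\]
\end{enumerate}
\end{thmintro}

The additivity of $q_2$ is a theorem of Fr{\o}yshov \cite{Fr}. The additivity of $q_3$ is left open in \cite[Remark 2]{DLM}. That remark announces a connected sum theorem of Daemi, Miller Eismeier and Scaduto, which gives additivity when one summand is homology cobordant to a sum of Seifert spaces and surgeries on knots. We do not use that announcement.

The difficulty in (iv) is that the diagonal of $SO(3)$ is not primitive on homology. As a result, the equivariant complex of a connected sum is related only to a twisted tensor product of the complexes of the summands. Our main observation is that the twist can be undone over suitable valuation rings, because the mod $2$ complex lifts to the integers.

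The definition of $\U$ is modeled on the knot invariant of the same name of Ozsv\'ath, Stipsicz and Szab\'o \cite{OSS}, and on Kronheimer and Mrowka's use of valuations \cite{KM}. The cobordism maps behind (iii) are those of \cite{DLM}.

\begin{corintro}\label{cor:bound}
For every homology sphere $Y$ and every $t$, we have $-S_+(Y)\le\U_Y(t)\le S_-(Y)$. Consequently $S_D(Y_1\#\cdots\#Y_n)\ge n$ whenever $q_3(Y_i)>0$ for all $i$, and $S_D(\#^nY)$ grows linearly in $n$ whenever $q_2(Y)\ne0$.
\end{corintro}

\begin{proof}
By the proof of \cite[Corollary 1]{DLM}, $Y$ bounds a simply-connected manifold with $b^-=S_-(Y)$. Apply Theorem \ref{thm:U} to this manifold and to the corresponding one for $-Y$.
\end{proof}

Dai, Hom, Stoffregen and Truong \cite{DHST} found a $\Z^\infty$ summand of the homology cobordism group using involutive Heegaard Floer homology. The slope argument of \cite{OSS} now gives one using instantons.

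\begin{corintro}
The Brieskorn spheres $\Sigma(2,2a+1,4a+1)$, $a\ge1$, are a basis of a $\Z^\infty$ summand of the homology cobordism group.
\end{corintro}

\begin{proof}
By Theorem \ref{thm:U}(i), the drop in the slope of $\U_Y$ at $t=1/a$ is divisible by $a$, and it is zero for all but finitely many $a$. The quotients define a homomorphism to $\bigoplus_{a\ge1}\Z$. By Proposition \ref{prop:torus}, it sends the given manifolds to the standard basis.
\end{proof}

\begin{remintro}
Auckly asked whether every connected sum of $n$ nontrivial homology spheres has $S_D\ge n$ \cite[Problem 3.102]{Kir}. We do not settle this question. No homology cobordism invariant can do so, as the manifolds $\#^n(P\#-P)$ show. We also make no claim about the extension of $q_3$ to rational homology spheres given in \cite{DLM}.
\end{remintro}

\subsubsection*{Outline}
Section \ref{sec:def} defines $\U$ and proves Theorem \ref{thm:U}(i)--(iii). Section \ref{sec:add} proves additivity. Section \ref{sec:comp} finds surgeries on knots for which $q_3=0$ although $\U$ takes values close to $1$. Section \ref{sec:top} replaces connected sums of such manifolds by hyperbolic manifolds of weight one, and proves Theorem \ref{thm:main}.

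\section{The invariant $\U$}\label{sec:def}

\subsection{The cellular instanton complex}\label{sec:cell}

We review what we need from \cite[Sections 2.1 and 4]{DLM}. Let $\F=\F_2$ and $G=SO(3)$. The group $G$ has a cell structure with one cell $e_i$ in each dimension $0\le i\le3$, for which multiplication is cellular and the $1$-skeleton is $SO(2)$. Writing $\chi_i$ for $e_i$ modulo $2$, we have
\[
A:=\Ccell_*(G;\F)=\Lambda(\chi_1,\chi_2),\qquad \chi_3=\chi_1\chi_2 .
\]
Let $\bar A$ be the span of $\chi_1,\chi_2,\chi_3$.

Fix a small regular perturbation of the Chern--Simons functional of a homology sphere $Y$. Its critical orbits $\cO_\alpha$ in the framed configuration space have gradings $|\alpha|\in\Z/8$. The orbit $\cO_\theta$ of the trivial connection is a point, with $|\theta|=0$. Every other orbit is identified with $G$ by a choice of basepoint $p_\alpha$. We let $\cO_\theta$ act as the identity, so that each $\cO_\alpha$ acts on every $G$-space.

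Let $F(\alpha,\beta)$ be the space of unparametrized, possibly broken, framed trajectories from $p_\alpha$ to $\cO_\beta$, and let $\ev:F(\alpha,\beta)\to\cO_\beta$ be the endpoint map. Its dimension is $|\alpha|-|\beta|-1$ modulo $8$. We keep only the part of dimension at most $6$, where there is no bubbling. This is a compact stratified-smooth manifold, and
\begin{equation}\label{eq:faces}
\partial F(\alpha,\beta)=\bigsqcup_\gamma F(\alpha,\gamma)\times F(\gamma,\beta),\qquad \ev(u,v)=\ev(u)\cdot\ev(v).
\end{equation}

The maps $\ev$ are made cellular by a coherent homotopy. We spell out one way to do this, since it will be used again. At each end, a connection has a $G$-torsor of asymptotic frames over the basepoint. This torsor is $\cO_\alpha$ if the limit $\alpha$ is irreducible. A broken connection includes an identification of the adjacent torsors at each break; at $\theta$ this is the gluing parameter. Parallel transport gives an isomorphism from the incoming to the outgoing torsor. These isomorphisms compose along broken connections, and they determine both $\ev$ and the product decompositions in \eqref{eq:faces}. One homotopes the isomorphisms by induction on the dimension of the moduli space. On the boundary the homotopy is dictated by composition, and it is extended over the interior so that $\ev$ becomes cellular.

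Put $\fm_{\alpha\beta}=\ev_*[F(\alpha,\beta)]$. The complex called $\widetilde C(Y)$ in \cite{DLM} is the dg $A$-module
\[
M=M(Y)=\bigoplus_\alpha\Ccell_*(\cO_\alpha;\F)=(A\otimes C)\oplus\F\theta,\qquad dp_\alpha=\sum_\beta\fm_{\alpha\beta},
\]
where $C$ is spanned by the irreducible critical points. For $\zeta\in C$ one writes
\[
d\zeta=d_1\zeta+\chi_1d_2\zeta+\chi_2d_3\zeta+\chi_3d_4\zeta+\delta_1(\zeta)\theta,\qquad d\theta=\chi_3\delta_4,
\]
where $d_i:C\to C$ has degree $-i$ and $\delta_4\in C$. The homology of $(C,d_1)$ is Floer's group $I(Y)$ over $\F$. The chain maps $d_2,d_3$ induce Fr{\o}yshov's operators $u_2,u_3$ on $I(Y)$, which are nilpotent \cite[Proposition 6.5]{Fr}. The module $M(-Y)$ is dual to $M(Y)$, with $\theta$ dual to $\theta$.

The definition of $q_3$ in \cite[Section 2.1]{DLM} says that $-q_3(Y)$ is the least degree in $y$ of a nonzero series
\begin{equation}\label{eq:q3}
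c(y)+\sum_{i\ge0}\delta_1(d_3^i\zeta)\,y^{-i-1},\qquad c\in\F[y],\quad d_1\zeta=0,\quad c(d_3)\delta_4+d_2\zeta\in\operatorname{im}d_1 .
\end{equation}
Exchanging $d_2$ and $d_3$ defines $q_2(Y)$.

\subsection{Valuations and the definition of $\U$}

Let $R=\F[x,y]$ and $\K=\F(x,y)$. Give $\widehat M=M\otimes R$ the differential
\[
D=d+x\chi_1+y\chi_2 .
\]
For $z=z_0+\chi_1z_1+\chi_2z_2+\chi_3z_3+c\theta$ this reads
\begin{align}\label{eq:D}
Dz={}&d_1z_0+\chi_1\big((d_2+x)z_0+d_1z_1\big)+\chi_2\big((d_3+y)z_0+d_1z_2\big)\\
&+\chi_3\big(d_4z_0+(d_3+y)z_1+(d_2+x)z_2+d_1z_3+c\delta_4\big)+\delta_1(z_0)\theta.\nonumber
\end{align}
Filter $\widehat M$ by $\chi_1M\subset\ker\chi_1\subset M$. The middle quotient is $R\theta$. Each of the other two pieces is the mapping cone of $d_3+y$ on $C\otimes R$, and becomes acyclic when $y$ is inverted because $u_3$ is nilpotent. Hence $H(\widehat M[y^{-1}])$ is free of rank one over $R[y^{-1}]$. It has a preferred generator $\omega$, represented by any cycle in $\theta+\chi_1\widehat M[y^{-1}]$. If $d_3^N\delta_4=d_1\eta$, one such cycle is
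\begin{equation}\label{eq:omega}
\omega=\theta+\chi_1\sum_{i<N}y^{-i-1}d_3^i\delta_4+y^{-N}\chi_3\eta .
\end{equation}
All of this remains true after setting $x=0$. By \eqref{eq:D}, the functional
\[
\rho(z)=c+\delta_1(d_3+y)^{-1}z_2
\]
on $M\otimes\K$ vanishes on boundaries. It also satisfies $\rho\chi_1=0$ and $\rho(\omega)=1$.

For $t>0$, let $\nu_t$ be the valuation on $\K$ whose value on a polynomial is the least $it+j$ over its monomials $x^iy^j$. Let $V=V_t\supset R$ be its valuation ring. Every nonzero element of $\K$ is a Laurent monomial times a unit of $V$.

A square-zero endomorphism $D$ of a finite free module over a valuation ring has a \emph{normal form}: there is a basis $a_i,b_i,\xi_j$ with
\begin{equation}\label{eq:normal}
Da_i=\mu_ib_i,\qquad \mu_i\neq0,\qquad Db_i=D\xi_j=0 .
\end{equation}
To see this, split off $\ker D$ and put the map from a complement to $\ker D$ in Smith normal form. Over $V$ we may take the $\mu_i$ to be Laurent monomials.

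\begin{definition}
Let $X$ be a finite free complex over $R$, and let $\omega$ be a free generator of $H(X[y^{-1}])$. Choose a generator $\xi$ of $H(X\otimes V_t)/\mathrm{torsion}$, and write $\omega=c\,\xi$ with $c\in\K$. We set $\U_X(t)=\nu_t(c)$. For a homology sphere $Y$ we set $\U_Y=\U_{\widehat M(Y)}$.
\end{definition}

Independence of the auxiliary choices will follow from Theorem \ref{thm:U}(iii), applied to $I\times Y$. Clearly $\U_{S^3}=0$.

\begin{lemma}\label{lem:compare}
Suppose that a $V_t$-linear map $H(X\otimes V_t)\to H(X'\otimes V_t)$, extended over $\K$, sends $\omega$ to $\ell\omega'$. If $\ell\in R[y^{-1}]$ contains the monomial $y^k$, then $\U_{X'}(t)\ge\U_X(t)-k$.
\end{lemma}

\begin{proof}
The map sends $\xi$ to $v\xi'$ with $v\in V_t$, so $cv=\ell c'$. Now use $\nu_t(v)\ge0$ and $\nu_t(\ell)\le k$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:U}(i) and (ii)]
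The complexes $\widehat M(\pm Y)$ are dual. Their cycles \eqref{eq:omega} pair to $1$, and by \eqref{eq:normal} their generators $\xi$ pair to a unit. This proves (ii).

Let $r$ be the rank of $D$. In a basis \eqref{eq:normal}, the $r\times r$ minors of $D$ generate the ideal $(\prod\mu_i)$. The $(r+1)\times(r+1)$ minors of the augmented matrix $[D\,|\,\omega]$ generate the fractional ideal $(c\prod\mu_i)$. Neither depends on the basis. Computing in a basis of $M$ instead, we get
\begin{equation}\label{eq:minors}
\U_Y(t)=\min\nu_t\big(\text{$(r+1)$-minors of }[D\,|\,\omega]\big)-\min\nu_t\big(\text{$r$-minors of }D\big),
\end{equation}
where the minors are fixed elements of $\F[x,y^{\pm1}]$. So $\U_Y$ is piecewise linear as claimed.

The same computation applies over $\F[y]_{(y)}$ after setting $x=0$, where $D$ still has rank $r$ and $\omega$ is still nonzero. Thus some minor in each collection survives at $x=0$. For large $t$ both minima in \eqref{eq:minors} are therefore attained by monomials not involving $x$, and $\U_Y(t)$ is the $y$-adic valuation of the corresponding coefficient $c$ for the complex $(M[y],d+y\chi_2)$.

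In that complex, division with remainder shows that every cycle is homologous to one with $z_2,z_3\in C$. By \eqref{eq:D}, such a cycle has $z_0=0$, $d_1z_2=0$ and $c(d_3)\delta_4+d_2z_2=d_1z_3$, where $c(y)$ is its coefficient of $\theta$. Conversely, every solution of these equations extends to a cycle. So the values of $\rho$ on cycles are exactly the series \eqref{eq:q3}. They form a fractional ideal of $\F[y]$ which becomes the unit ideal when $y$ is inverted, and this ideal must be $y^{-q_3(Y)}\F[y]$. Hence $\U_Y(t)=q_3(Y)$ for large $t$.

Exchanging $(\chi_1,d_2,x)$ with $(\chi_2,d_3,y)$ gives a generator $\omega^*$ of $H(\widehat M[x^{-1}])$. Both $\omega$ and $\omega^*$ generate the homology over $R[x^{-1},y^{-1}]$, so $\rho(\omega^*)$ is a Laurent monomial. By the analogue of \eqref{eq:omega}, it is $1$ plus terms with negative powers of $x$. Hence $\omega^*=\omega$ in homology. The preceding argument, with the variables exchanged, now gives $\U_Y(t)=q_2(Y)t$ for small $t$.
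\end{proof}

\begin{lemma}\label{lem:nilp}
If $u_2^N=0$ on $I(Y)$, then $|\U_Y(t)|\le Nt$.
\end{lemma}

\begin{proof}
The cycle $x^N\omega^*$ has coefficients in $R$, so $\U_Y(t)\ge-Nt$. The same holds for $-Y$.
\end{proof}

\subsection{Indefinite cobordisms}

The next statement collects results from \cite[Sections 3.2, 4.2, 5.1 and 5.3]{DLM}. For each module $L$ appearing in it, there is an isomorphism
\[
\Phi:H\big(L((y^{-1})),\,d+y\chi_2\big)\longrightarrow H(L,\chi_2)((y^{-1})),
\]
which comes from the theory of $\mathcal S$-complexes \cite{DS}. For the module of a homology sphere, $\Phi$ is induced by $\rho$.

\begin{theorem}[Daemi--Liu--Miller Eismeier]\label{thm:DLM}
Let $W:Y\to Y'$ be a cobordism of homology spheres with $H_1(W;\F)=0$, and let $k=b^+(W)$. If $k=0$, there is a dg $A$-module map $M(Y)\to M(Y')$ which acts under $\Phi$ as $1+O(y^{-1})$. If $k>0$, there are maps of finite-dimensional dg $A$-modules
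\[
M(Y)=M_0\xrightarrow{\lambda_1}SM_1\xleftarrow{\iota_1}M_1\xrightarrow{\lambda_2}\cdots\xrightarrow{\lambda_k}SM_k\xleftarrow{\iota_k}M_k=M(Y').
\]
Each $\iota_i$ is injective, and its cokernel is acyclic and annihilated by $\bar A$. Under $\Phi$, the map $\iota_i$ acts as $y^{-1}+O(y^{-2})$ and $\lambda_i$ acts as $\varepsilon_i+O(y^{-1})$, where $\varepsilon_k\cdots\varepsilon_1=1$.
\end{theorem}

Here the $M_i$ belong to rational homology spheres which cut $W$ into pieces with $b^+=1$, and $SM_i$ is the suspension complex.

\begin{proof}[Proof of Theorem \ref{thm:U}(iii)]
Surgery on loops arranges $H_1(W;\F)=0$ without changing $b^\pm$. Tensor the modules in Theorem \ref{thm:DLM} with $R$, and give them the differentials $d+x\chi_1+y\chi_2$. Each $\iota_i$ has free contractible cokernel, so it is a homotopy equivalence. We obtain a chain map $\widehat M(Y)\to\widehat M(Y')$, which sends $\omega$ to $\ell\omega'$ for some $\ell\in R[y^{-1}]$. Setting $x=0$ shows that $\ell(0,y)$ has leading term $y^{b^+(W)}$. Lemma \ref{lem:compare} gives the first inequality. The second is the first for the reversed cobordism $\overline W:Y'\to Y$.
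\end{proof}

\section{Connected sums}\label{sec:add}

Throughout this section we fix $t$, and write $V=V_t$ and $M_V=\widehat M\otimes_RV$. We give a chain of dimension $k$ \emph{weight} $k$, and we give $x$ and $y$ weights $-2$ and $-3$. The Floer gradings of the orbits do not contribute to weight.

\subsection{The integral lift}

\begin{lemma}\label{lem:null}
Let $a\in\bar A\otimes V$.
\begin{enumerate}[label=(\alph*)]
\item The endomorphism $ya$ of $M_V$ is null-homotopic.
\item If $[D,H]=ya$, then $[H,y\chi_2]$ is null-homotopic.
\end{enumerate}
\end{lemma}

\begin{proof}
Since $A$ acts by chain maps, for (a) it is enough to treat $y\chi_1$ and $y\chi_2$.

The framed moduli spaces have coherent orientations \cite{Don,ME,DM}. These can be normalized so that the face $F(\alpha,\gamma)\times F(\gamma,\beta)$ in \eqref{eq:faces} has sign $(-1)^{|\alpha|-|\gamma|}$. The chains $\fm_{\alpha\beta}$ are then integral, and
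\[
d(e_ip_\alpha)=(\partial e_i)p_\alpha+(-1)^ie_i\sum_\beta\fm_{\alpha\beta}
\]
makes $M_\Z=\bigoplus_\alpha\Ccell_*(\cO_\alpha;\Z)$ a $\Z/8$-graded dg module over $\Ccell_*(G;\Z)$ which reduces to $M$. In this algebra $\partial e_1=0$, $\partial e_2=2e_1$ and $e_1^2=e_2^2=0$. Differentiating $e_2^2=0$ gives $e_1e_2=-e_2e_1$. Let $\epsilon$ act on $M_\Z$ by $(-1)^{\deg}$, and put $\widetilde D=d+xe_1+y\epsilon e_2$. From $de_1+e_1d=0$ and $de_2-e_2d=2e_1$ we find
\begin{equation}\label{eq:curv}
\widetilde D^2=-2y\epsilon\,e_1(1+xe_2).
\end{equation}

Let $\Pi$ be the monoid of Laurent monomials with $\nu_t\ge0$. Then $V$ is the localization of $\F[\Pi]$ at the prime ideal $\{\nu_t>0\}$. Localizing $\Z[\Pi]$ at the preimage of this ideal gives a torsion-free local ring $\widetilde V$ with $\widetilde V/2=V$. Lift a basis \eqref{eq:normal} of $M_V$ to a basis of $M_\Z\otimes\widetilde V$, and lift the $\mu_i$. This gives a second lift $\widetilde D_0$ of $D$, with $\widetilde D_0^2=0$. Write $\widetilde D=\widetilde D_0+2H_0$. Substituting in \eqref{eq:curv}, dividing by $2$ and reducing modulo $2$, we get
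\[
[D,H_0]=y\chi_1(1+x\chi_2).
\]
The chain map $1+x\chi_2$ is its own inverse, so $y\chi_1$ is null-homotopic.

The derivation $\vartheta=y\,\partial/\partial y$ preserves $\F[\Pi]$, and hence $V$. Apply it to matrix entries in a basis of $M$, so that $\vartheta D=y\chi_2$. Write $D=QD_0Q^{-1}$ with $D_0$ in normal form. Then
\[
y\chi_2=[D,(\vartheta Q)Q^{-1}]+Q(\vartheta D_0)Q^{-1}.
\]
Each $\mu_i$ is a monomial, so $\vartheta\mu_i$ is $0$ or $\mu_i$. Thus $\vartheta D_0$ is the commutator of $D_0$ with the projection onto the span of certain $a_i$. This proves (a).

For (b), apply $\vartheta$ to $[D,H]=ya$. The result is $[y\chi_2,H]=[D,\vartheta H]+y(a+\vartheta a)$, which is null-homotopic by (a).
\end{proof}

\subsection{Twisted tensor products}

Let $M=M(Y)$ and $M'=M(Y')$. A \emph{twist} is an element $\sigma\in(\bar A\otimes\bar A)[x,y]$ of weight $2$. It is a linear combination of
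\begin{equation}\label{eq:twists}
\chi_1\otimes\chi_1,\qquad x\,\chi_i\otimes\chi_{4-i},\qquad y\,\chi_2\otimes\chi_3,\qquad y\,\chi_3\otimes\chi_2,\qquad x^2\chi_3\otimes\chi_3 .
\end{equation}
Let $E_\sigma$ be $(M\otimes M')[x,y]$ with differential $\mathcal D+y\sigma$, where $\mathcal D=D\otimes1+1\otimes D'$.

\begin{prop}\label{prop:untwist}
The module $H(E_\sigma[y^{-1}])$ is freely generated by a cycle $\omega_\sigma$ which is congruent to $\omega\otimes\theta$ modulo $M\otimes\chi_1M'$. For this generator, $\U_{E_\sigma}=\U_Y+\U_{Y'}$.
\end{prop}

\begin{proof}
Write $y\sigma=\sum_{j=1}^3\phi_j\otimes\chi_j$ with $\phi_j\in y\bar A[x,y]$. Filter $E_\sigma$ using $\chi_1M'\subset\ker\chi_1\subset M'$. The middle quotient is $\widehat M\otimes\theta$. Each of the other pieces is the cone of $y+d_3'+\phi_2$ on $\widehat M\otimes C'$. The maps $d_3'$ and $\phi_2$ commute and are nilpotent on homology, so these pieces become acyclic when $y$ is inverted. This proves the first claim, and shows that the class of $\omega_\sigma$ is unique.

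Now work over $V$. If $[D,H]=\phi$, conjugation by the involution $1+H\otimes\chi_j$ changes $\mathcal D$ to $\mathcal D+\phi\otimes\chi_j$. By Lemma \ref{lem:null}(a), choose $H_1,H_2$ with $[D,H_j]=\phi_j$. Conjugating by $1+H_1\otimes\chi_1$ and then by $1+H_2\otimes\chi_2$ changes $\mathcal D+y\sigma$ to
\[
\mathcal D+\big(\phi_3+[H_1,\phi_2]\big)\otimes\chi_3 .
\]
By \eqref{eq:twists}, $\phi_2=y\chi_2\,b$ for some $b\in A[x,y]$. So
\[
[H_1,\phi_2]=[H_1,y\chi_2]\,b+y\chi_2\,[H_1,b].
\]
Here $b$ is a chain map, and so is $[H_1,b]$ because $\phi_1$ commutes with $b$. By Lemma \ref{lem:null}, both terms are null-homotopic, as is $\phi_3$. A third conjugation, by some $1+H_3\otimes\chi_3$, therefore leaves the differential $\mathcal D$.

We have found an isomorphism $E_\sigma\otimes V\cong M_V\otimes_VM'_V$. It preserves the filtration and is the identity on the middle quotient, so it takes the class of $\omega_\sigma$ to that of $\omega\otimes\omega'$. By \eqref{eq:normal}, $\xi\otimes\xi'$ generates the homology of the tensor product modulo torsion. The second claim follows.
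\end{proof}

\subsection{The diagonal of $SO(3)$}

The diagonal $\Delta:G\to G\times G$ is not cellular, so we enlarge our supply of chains. For a compact semialgebraic set $X$, let $\Csa_*(X)$ be the complex of semialgebraic chains over $\F$. It is the direct limit of the simplicial chain complexes of the semialgebraic triangulations of $X$; compare \cite[Section 9.2]{KS}. It computes $H_*(X;\F)$, is functorial for continuous semialgebraic maps, and has a strictly associative and commutative cross product. A $k$-chain carried by a set of dimension less than $k$ is zero.

In particular, $\cB=\Csa_*(G\times G)$ is a dg algebra which vanishes above dimension $6$. It contains $A\otimes A$ as a subalgebra of cycles mapping isomorphically to homology. Put
\[
\tau=x\chi_1+y\chi_2,\qquad \tau_\Delta=\Delta_*\tau,\qquad \tau_0=\tau\otimes1+1\otimes\tau .
\]
An element $\psi\in\cB[x,y]$ of weight $-1$ with $\partial\psi=\psi^2$ gives a differential $d+\psi$ on $N[x,y]$, for any dg $\cB$-module $N$. Conjugation by a unit $g\in\cB[x,y]$ of weight zero replaces $\psi$ by $g*\psi=g\psi g^{-1}+(\partial g)g^{-1}$, which satisfies the same equation.

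\begin{lemma}\label{lem:diag}
There are a twist $\sigma$ and a unit $g\in1+(x,y)\cB[x,y]$ of weight zero such that $g*\tau_\Delta=\tau_0+y\sigma$.
\end{lemma}

\begin{proof}
Let $\mathcal I\subset\cB$ be the dg ideal of chains killed by both projections to $G$. It is a complement to $\Csa_*(G\vee G)$, so its homology is represented by $\bar A\otimes\bar A$. We have $\tau_\Delta-\tau_0\in\mathcal I[x,y]$. We will conjugate repeatedly by elements $1+\mu u$ of weight zero, where $\mu\neq1$ is a monomial and $u\in\mathcal I$. These are units because $u$ is nilpotent. Such a step preserves the condition $\psi-\tau_0\in\mathcal I[x,y]$. It adds $\partial u$ to the coefficient $\psi_\mu$ of $\mu$, and otherwise affects only the coefficients of proper multiples of $\mu$.

First take $\mu=x$, and let $u$ be a $2$-chain in the torus $SO(2)\times SO(2)$ with $\partial u=\Delta_*\chi_1+\chi_1\otimes1+1\otimes\chi_1$. Afterwards the coefficient of $x$ agrees with that of $\tau_0$. For $i\ge2$ the coefficient of $x^i$ is a $(2i-1)$-chain in the torus, so it vanishes. Thus $\psi\equiv\tau_0$ modulo $y$.

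Next go through the monomials $\mu$ divisible by $y$ in order of decreasing weight. By induction, the coefficients of the proper divisors of $\mu$ lie in $A\otimes A$. The equation $\partial\psi=\psi^2$ shows that $\partial\psi_\mu\in A\otimes A$, and so $\partial\psi_\mu=0$. Therefore $(\psi-\tau_0)_\mu=s+\partial u$ with $s\in\bar A\otimes\bar A$ and $u\in\mathcal I$, and we conjugate by $1+\mu u$. The process ends because $\cB$ vanishes above dimension $6$.
\end{proof}

\subsection{The pair-of-pants map}

Consider the $\cB$-module
\[
N=\bigoplus_{\alpha,\alpha'}\Csa_*(\cO_\alpha\times\cO_{\alpha'}),
\]
where $\alpha$ and $\alpha'$ run over the critical orbits of $Y$ and $Y'$. For a chain $c$ in $\cO_\gamma\times\cO_{\alpha'}$, let $c\cdot\fm_{\gamma\alpha}$ be the pushforward of $c\times\fm_{\gamma\alpha}$ under $((h,z),w)\mapsto(h\cdot w,z)$. Define $c\cdot\fm'_{\gamma'\alpha'}$ in the same way, using the second factor.

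For irreducible $\gamma$ this operation is clearly $\cB$-linear. For $\gamma=\theta$ the chain $\fm_{\theta\alpha}$ is a multiple of $[G]$. Linearity then holds because a shear $(h,w)\mapsto(h,hw)$ fixes the product of any chain with $[G]$. The same two observations show that $(c\cdot\fm_{\beta\gamma})\cdot\fm_{\gamma\alpha}=c\cdot(\fm_{\beta\gamma}\cdot\fm_{\gamma\alpha})$. The operations on the two factors commute, and the chains $\fm$ are cycles modulo $2$. Since $d^2=0$ on $M$ and $M'$, the formula
\[
d_Nc=\partial c+\sum c\cdot\fm+\sum c\cdot\fm'
\]
makes $N$ a dg $\cB$-module. It contains $M\otimes M'$ as a dg $(A\otimes A)$-submodule.

\begin{prop}\label{prop:pants}
There is a chain map $f:M(Y\#Y')\to N$ such that $f(az)=(\Delta_*a)f(z)$ for $a\in A$, and such that $f(\theta)$ is $\theta\otimes\theta$ plus chains of positive dimension.
\end{prop}

\begin{proof}
Let $Z:Y\#Y'\to Y\sqcup Y'$ be the $3$-handle cobordism, with paths from the incoming basepoint to the two outgoing basepoints. Instantons on $Z$ are the usual tool for connected sums; see \cite{Fuk}, \cite[Section 7.4]{Don} and \cite[Section 2.3]{DLM}. Since $H_1(Z)=H_2(Z)=0$, the only reducible instanton is the trivial connection, and it is regular. After a small generic perturbation all moduli spaces are regular.

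Let $F(\beta;\alpha,\alpha')$ be the space of possibly broken framed instantons starting at $p_\beta$, with its endpoint map $\ev$ to $\cO_\alpha\times\cO_{\alpha'}$. Its dimension is $|\beta|-|\alpha|-|\alpha'|$ modulo $8$. We keep the part of dimension at most $7$. A bubble would lower this dimension by $8$, so this part is compact. By the standard gluing theory it is a stratified-smooth manifold, with the following faces and endpoint maps:
\begin{equation}\label{eq:pantsfaces}
\begin{array}{ll}
F(\beta,\gamma)\times F(\gamma;\alpha,\alpha'),&\quad(u,v)\mapsto\ev(u)\cdot\ev(v),\\[2pt]
F(\beta;\gamma,\alpha')\times F(\gamma,\alpha),&\quad(v,u)\mapsto\big(\ev_1(v)\cdot\ev(u),\ \ev_2(v)\big),\\[2pt]
F(\beta;\alpha,\gamma')\times F(\gamma',\alpha'),&\quad(v,u)\mapsto\big(\ev_1(v),\ \ev_2(v)\cdot\ev(u)\big).
\end{array}
\end{equation}
The first line uses the diagonal action.

Call a map from a stratified-smooth manifold \emph{tame} if it is cellular for some semialgebraic triangulation of the target. Equivalently, each closed stratum of dimension $k$ maps into a semialgebraic set of dimension at most $k$. A tame map has a fundamental chain in $\Csa_*$, whose boundary is the sum of the fundamental chains of the faces \cite[Section 4.1]{DLM}.

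We make the endpoint maps tame by induction on dimension, homotoping the two parallel transport isomorphisms as in Section \ref{sec:cell}. Let $F=F(\beta;\alpha,\alpha')$ have dimension $k$. The homotopy on $\partial F$ is dictated by composition, and we extend it over $F$. The resulting map on $\partial F$ is tame by \eqref{eq:pantsfaces}, because the group actions are semialgebraic. If $\beta$ is irreducible, triangulate the target so that $\ev|_{\partial F}$ is cellular, and push $\ev$ into the $k$-skeleton relative to $\partial F$. If $\beta=\theta$, then $G$ acts on $F$ and $\ev$ must remain equivariant. Either the target is a point and there is nothing to do, or $G$ acts freely on both spaces. In the latter case we carry out the same step on the quotients and lift the homotopy.

Now set
\[
f(p_\beta)=\sum_{\alpha,\alpha'}\ev_*[F(\beta;\alpha,\alpha')].
\]
For $\beta=\theta$ each summand is carried by a $G$-invariant set of at most its own dimension, so it is killed by $\Delta_*\bar A$. Hence $f$ extends to a map with $f(az)=(\Delta_*a)f(z)$. The components of $d_Nf(p_\beta)+f(dp_\beta)$ of dimension at most $6$ vanish by \eqref{eq:pantsfaces}, and $N$ is zero in higher dimensions. So $f$ is a chain map. Finally, irreducible instantons in $F(\theta;\alpha,\alpha')$ come in free $G$-orbits, so the only $0$-dimensional contribution to $f(\theta)$ is the trivial connection.
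\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:U}(iv)]
Take $g$ and $\sigma$ from Lemma \ref{lem:diag}, and let $\widehat N$ be $N[x,y]$ with differential $D_N=d_N+\tau_0+y\sigma$. We have chain maps
\[
\widehat M(Y\#Y')\xrightarrow{\ gf\ }\widehat N\hookleftarrow E_\sigma .
\]
The inclusion is a quasi-isomorphism after tensoring with any $R$-algebra. Indeed, $N/(M\otimes M')$ is acyclic for $\partial$, and $\partial$ is the only term of $D_N$ that lowers dimension. The lowest-dimensional part of a cycle in the quotient is therefore $\partial w$ for some $w$, and adding $D_Nw$ removes it. After at most seven such steps nothing is left.

Let $\omega^\#$ be the cycle \eqref{eq:omega} for $Y\#Y'$. In homology $gf(\omega^\#)=\ell\omega_\sigma$ for some $\ell\in R[y^{-1}]$. We claim that $\ell$ contains the monomial $1$.

By \eqref{eq:omega} and Proposition \ref{prop:pants}, $gf(\omega^\#)$ is $\theta\otimes\theta$ plus terms of positive weight. In the procedure above we can then choose each $w$ with terms of weight at least $2$, and $D_N$ lowers weight by at most $1$. So $gf(\omega^\#)$ is homologous to a cycle $z\in E_\sigma[y^{-1}]$ which is again $\theta\otimes\theta$ plus terms of positive weight.

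Now set $x=0$. Each remaining term in \eqref{eq:twists} is divisible by $\chi_1$ in one factor, so $\rho\otimes\rho'$ vanishes on the boundaries of $E_\sigma$. It takes the value $1$ on $\omega_\sigma$. Expanded in powers of $y^{-1}$, it does not decrease weight. Therefore
\[
\ell(0,y)=(\rho\otimes\rho')(z|_{x=0})=1+O(y^{-1}),
\]
which proves the claim.

Lemma \ref{lem:compare} and Proposition \ref{prop:untwist} give $\U_{Y\#Y'}\le\U_Y+\U_{Y'}$. Applying this to $-Y$ and $-Y'$ gives the opposite inequality.
\end{proof}

\section{Surgeries on knots}\label{sec:comp}

We will use three standard facts about surgery. Here $-K$ denotes the reverse mirror image of $K$.

\begin{enumerate}[label=(S\arabic*)]
\item If $r<s<0$, there is a negative-definite $2$-handle cobordism $S^3_r(K)\to S^3_s(K)$ \cite[Section 2]{OS}.
\item If $r\in\Z$, $s\in\mathbb Q$ and $r,s,r+s\ne0$, there is a cobordism $S^3_r(K)\#S^3_s(K')\to S^3_{r+s}(K\#K')$ with a single $2$-handle, whose rational self-intersection is $-1/r-1/s$. The handle is attached along a $0$-framed band sum of meridians of $K$ and $K'$. After sliding $K'$ over $K$, this circle cancels $K$ in the surgery diagram. Compare \cite[Section 2]{OS}.
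\item Surgery with coefficient $pq\pm1$ on the $(p,q)$-cable of a knot gives the same manifold as surgery with coefficient $(pq\pm1)/p^2$ on the knot itself \cite{Gor}.
\end{enumerate}

\subsection{Torus knots}

The first lemma follows Fr{\o}yshov's approach to nilpotency \cite{Fr02,Fr}.

\begin{lemma}\label{lem:genus1}
If $Y$ is obtained from $S^3$ by $N$ successive $(\pm1)$-surgeries on knots of genus at most one, then $u_2^N=0$ on $I(Y)$.
\end{lemma}

\begin{proof}
The maps in Floer's exact triangle commute with $u_2$ \cite[Section 2.1]{DLM}. So it suffices to show that $u_2=0$ on the third term $I(Y_0,w)$. Here $Y_0$ is a zero-surgery, and it contains a torus $T$ on which $w$ is odd. Removing $T\times D^2$ from $I\times Y_0$ gives a connected cobordism between admissible pairs, and hence a map
\[
I(Y_0,w)\otimes I(T^3,w)\to I(Y_0,w).
\]
This map is onto, since gluing $T\times D^2$ back in recovers the identity. Moving the basepoint along a path shows that it intertwines $1\otimes u_2$ with $u_2$. Finally, $u_2=0$ on $I(T^3,w)$, whose two generators have gradings differing by $4$.
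\end{proof}

Let $T_a$ be the left-handed $(2,2a+1)$ torus knot. Then $\Sigma_a:=S^3_{-1}(T_a)=\Sigma(2,2a+1,4a+1)$, and $\Sigma_1=P$. We use Fr{\o}yshov's computation $q_2(\Sigma_a)=a$ \cite{Fr}. Only the lower bound is needed; it comes from the negative-definite plumbing bounded by $\Sigma_a$, whose lattice is $-\Gamma_{4a+4}$.

\begin{prop}\label{prop:torus}
For $a,k\ge1$ we have $\U_{S^3_{-1/k}(T_a)}(t)=\min(at,1)$.
\end{prop}

\begin{proof}
The knot $T_a$ is unknotted by $a$ crossing changes, and a crossing circle bounds a genus one surface in the knot complement. Lemmas \ref{lem:genus1} and \ref{lem:nilp} give $\U(t)\le at$, and Corollary \ref{cor:bound} gives $\U(t)\le1$.

By (S1), it suffices to prove the lower bound for $k=1$. The irreducible flat connections on $\Sigma_a$ are nondegenerate, with gradings of a single parity \cite{FS}. So $d_1=d_3=0$, and $d_2^a=0$ by Lemma \ref{lem:genus1}. Since $q_2(\Sigma_a)\ge a$, there is $\zeta\in C$ with $\delta_1d_2^{a-1}\zeta=1$ and $\delta_1d_2^i\zeta=0$ for $i<a-1$. By \eqref{eq:D},
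\[
z=\chi_1\zeta+\chi_2\,y\sum_{i<a}x^{-i-1}d_2^i\zeta
\]
is a cycle. It represents $x^{-a}\omega$, because $\rho(z)=x^{-a}$. Its coefficients have valuation at least $\min(0,1-at)$. Hence $\U(t)-at\ge\min(0,1-at)$.
\end{proof}

\subsection{Knots with $q_3=0$ and $\U$ close to $1$}

Let $L_a$ be the $(4a,-1)$-cable of the left-handed trefoil $T_1$, and let
\[
K_a=T_a\#-L_a .
\]
The cable is large enough to cancel the contribution of $T_a$ to $q_3$, but it has little effect on $\U(t)$ for small $t$. The conclusion $q_3=0$ below can also be deduced from the concordance homomorphism of Ghosh and Miller Eismeier \cite{GM}.

\begin{prop}\label{prop:bump}
For $a\ge1$, $k\ge2$ and $t\ge1/a$, we have $\U_{S^3_{-1/k}(K_a)}(t)=1-\min(t,1)$.
\end{prop}

\begin{proof}
A crossing circle which unknots $T_1$ also unknots $L_a$. It bounds a genus one surface outside a neighborhood of $T_1$, and hence in the complement of $L_a$. By Lemmas \ref{lem:genus1} and \ref{lem:nilp} and Corollary \ref{cor:bound},
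\[
\U_{S^3_{-1/2}(L_a)}(t)\le\min(t,1).
\]
By (S2) and (S1), there are negative-definite $2$-handle cobordisms
\[
S^3_{-1}(T_a)\#S^3_{1/2}(-L_a)\to S^3_{-1/2}(K_a)\to S^3_{-1/k}(K_a).
\]
Theorem \ref{thm:U} and Proposition \ref{prop:torus} give $\U_{S^3_{-1/k}(K_a)}(t)\ge\min(at,1)-\min(t,1)$.

For the upper bound, put $r=-4a-1$ and consider the composite cobordism
\begin{align*}
P\#S^3_{-1/k}(K_a)&\to S^3_r(L_a)\#S^3_{-1/k}(K_a)\to S^3_{r-1/k}(L_a\#K_a)\\
&\to S^3_{r-1/k}(T_a)\to S^3_r(T_a)\to S^3 .
\end{align*}
The first piece is negative-definite. It comes from (S1), since $S^3_r(L_a)=S^3_{r/(16a^2)}(T_1)$ by (S3). The second is (S2), and has $b^+=1$. The third is the homology cobordism given by a concordance from $L_a\#K_a$ to $T_a$. The fourth is (S1). The manifold $S^3_r(T_a)$ is a lens space by (S3), and the last piece is a punctured negative-definite linear plumbing.

Thus the composite has $b^+=1$. Its first homology vanishes, because it is built on a homology sphere from $2$-handles and a homology cobordism. By Theorem \ref{thm:U},
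\[
\min(t,1)+\U_{S^3_{-1/k}(K_a)}(t)\le1.\qedhere
\]
\end{proof}

\section{Hyperbolic examples of weight one}\label{sec:top}

For homology spheres, write $Y\preceq Y'$ if there is a cobordism $Y\to Y'$ with $H_1=0$ and $b^+=0$. This relation is transitive, is preserved by connected sums, and implies $\U_Y\le\U_{Y'}$. We will trap a hyperbolic manifold of weight one between two connected sums whose invariants $\U$ agree in the range we need.

\subsection{Two lemmas on knots}

A Haken manifold with boundary, other than a ball, is \emph{excellent} if its boundary is incompressible and all of its incompressible annuli and tori are boundary-parallel. Myers \cite[Theorem 1.1]{My} proved that a nonempty proper $1$-manifold which meets each boundary sphere at least twice is homotopic, relative to its endpoints, to one with excellent exterior. The next lemma uses his method.

\begin{lemma}\label{lem:hyp}
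Let $J$ be a knot in a homology sphere $Y$, and let $k\ne0$. Then $J$ is concordant in $I\times Y$ to a knot $J'$ for which $Y_{1/k}(J')$ is hyperbolic.
\end{lemma}

\begin{proof}
Choose a $2$-strand string link $\beta$ with excellent exterior, and let $\bar\beta$ be its reflection. The product $\beta\bar\beta$ is concordant to the trivial string link. Its exterior $X'$ is the double of that of $\beta$ along a pair of pants, and is excellent by the gluing lemma \cite[Lemma 2.1]{My}.

Choose a proper arc $\gamma$ in the exterior of $J$ whose own exterior $X$ is excellent. Let $U_1,U_2\subset\partial X$ be meridional annuli of $J$ which together separate the endpoints of $\gamma$ on the boundary torus. The rest of $\partial X$ is a four-holed sphere. A neighborhood of $\gamma$, together with the two adjacent segments of the neighborhood of $J$, is a ball which meets $J$ in a trivial tangle. Replace this tangle by $\beta\bar\beta$ to obtain $J'$. Then
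\[
Y_{1/k}(J')=Q\cup X',\qquad Q=X\cup_{U_1\cup U_2}\mathcal T,
\]
where $\mathcal T$ is the surgery solid torus and $\partial Q=\partial X'$ has genus two.

The annuli $U_i$ are incompressible in $X$, and also in $\mathcal T$ because $k\ne0$. So $Q$ is irreducible. Suppose that a compressing disk for $\partial Q$ meets $U_1\cup U_2$ minimally. It cannot lie in $X$ or in $\mathcal T$, so it has an outermost subdisk whose boundary crosses one annulus once and misses the other. This is impossible in $X$, whose boundary is incompressible. It is impossible in $\mathcal T$, where the two annuli are parallel. Hence $\partial Q$ is incompressible.

An incompressible torus in $Q$ cannot lie in $X$ or in $\mathcal T$, so it can be arranged to meet $X$ in incompressible annuli. These are boundary-parallel. Since $U_1$ and $U_2$ are not parallel in $\partial X$, the annuli can be pushed into $\mathcal T$, a contradiction. In the same way, an incompressible torus in $Q\cup X'$ could be pushed out of $X'$, so there is none. Thus $Y_{1/k}(J')$ is a Haken homology sphere with no incompressible torus. Such a manifold is not Seifert fibered, and it is hyperbolic by Thurston's theorem \cite{Th}.
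\end{proof}

\begin{lemma}\label{lem:slice}
Let $\Gamma$ be a knot in a homology sphere $Y$ which normally generates $\pi_1(Y)$, and let $W_\pm:Y\to Y_{\pm1}(\Gamma)$ be the surgery cobordisms. There is a knot $J$ homotopic to $\Gamma$ which bounds an embedded disk in each of $W_+$ and $W_-$, null-homologous relative to $Y$.
\end{lemma}

\begin{proof}
The group $\pi_1(Y)$ is perfect and is generated by the conjugates of $[\Gamma]$. So we can write $[\Gamma]=\prod_{j=1}^g[a_j,b_j]$, where all $a_j$ and $b_j$ are conjugates of $[\Gamma]$.

Take disjoint framed links $\mathcal L_+$ and $\mathcal L_-$, where $\mathcal L_\pm$ consists of $g$ parallel copies of $\Gamma$ with respect to the framing $\pm1$. Regard their components as annuli. Join them to a small ball by disjoint arcs, chosen so that the components of $\mathcal L_+$ represent the $a_j$ and those of $\mathcal L_-$ represent the $b_j$. Push a finger of each annulus along its arc into the ball. Inside the ball, plumb the $j$th annuli of the two links together, and join the resulting punctured tori by bands. We obtain a surface $\Sigma$ of genus $g$ whose boundary $J$ represents $\prod[a_j,b_j]$.

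The $a$-curves of $\Sigma$, with the surface framing, form a link isotopic to $\mathcal L_+$. They bound disjoint framed parallel copies of the core of the handle in $W_+$. Compressing $\Sigma$ along these gives a disk homologous to $\Sigma$. The $b$-curves give such a disk in $W_-$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:main}}

\begin{prop}\label{prop:trap}
Let $K^1,\dots,K^N$ be knots in $S^3$, with $N\ge1$. Let $\epsilon_i=\pm1$ and $k_i=4\epsilon_i$. There is a hyperbolic homology sphere $Y$ of weight one, obtained from $S^3$ by successive surgeries on knots with coefficients $\epsilon_1,\dots,\epsilon_N$, such that
\[
\#_{i=1}^NS^3_{1/(k_i+1)}(K^i)\ \preceq\ Y\ \preceq\ \#_{i=1}^NS^3_{1/(k_i-1)}(K^i).
\]
\end{prop}

\begin{proof}
Call the two connected sums $Y_N^-$ and $Y_N^+$. By induction on $N$, we construct $Y$ together with a normally generating knot $\Gamma\subset Y$ such that
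\begin{equation}\label{eq:ind}
Y_N^-\preceq Y_{+1}(\Gamma),\qquad Y_{-1}(\Gamma)\preceq Y_N^+ .
\end{equation}
This suffices, since $Y_{+1}(\Gamma)\preceq Y\preceq Y_{-1}(\Gamma)$. The induction starts at $N=0$ with the unknot in $S^3$.

Suppose that $(Y,\Gamma)$ is given, and let $K$, $\epsilon$ and $k=4\epsilon$ be the next data. Take $J$ from Lemma \ref{lem:slice}. By Lemma \ref{lem:hyp}, choose $J'$ concordant to $J\#K$ so that $Y'=Y_{1/k}(J')$ is hyperbolic. By (S3), $Y'$ is $\epsilon$-surgery on the $(2,\epsilon)$-cable of $J'$. Let $\Gamma'\subset Y'$ be the core of the $1/k$-surgery. Since $J'$ is homotopic to $\Gamma$,
\[
\pi_1(Y')/\langle\!\langle\Gamma'\rangle\!\rangle=\pi_1(Y\setminus J')/\langle\!\langle\mu,\lambda\rangle\!\rangle=\pi_1(Y)/\langle\!\langle J'\rangle\!\rangle=1,
\]
where $\mu,\lambda$ are the meridian and longitude of $J'$.

The disk bounded by $J$ in $W_\pm$ gives a null-homologous annulus from $J'$ to a copy of $K$ in a ball in $Y_{\pm1}(\Gamma)$. For $j\ne0$, performing $1/j$-surgery along this annulus gives a cobordism
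\[
Y_{1/j}(J')\to Y_{\pm1}(\Gamma)\#S^3_{1/j}(K).
\]
The first homology of the annulus complement is generated by a meridian, so this cobordism has $H_1=0$. It has the Euler characteristic of $W_\pm$, and a generator of $H_2(W_\pm)$ can be represented away from the annulus. So its intersection form is $\langle\pm1\rangle$. Together with \eqref{eq:ind}, this gives
\[
Y_N^-\#S^3_{1/j}(K)\preceq Y_{1/j}(J')\preceq Y_N^+\#S^3_{1/j}(K).
\]
Finally, $Y'_{\pm1}(\Gamma')=Y_{1/(k\pm1)}(J')$. Taking $j=k+1$ on the left and $j=k-1$ on the right proves \eqref{eq:ind} for $(Y',\Gamma')$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Fix $a>m+n$. Apply Proposition \ref{prop:trap} to $m$ copies of the right-handed trefoil $-T_1$ with $\epsilon=+1$, and $n$ copies of $K_a$ with $\epsilon=-1$. The resulting hyperbolic homology sphere $Y$ satisfies (i) and (iii). By additivity and Propositions \ref{prop:torus} and \ref{prop:bump}, the two connected sums which trap $Y$ have the same invariant for $t\ge1/a$. Therefore
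\[
\U_Y(t)=n-(m+n)\min(t,1)\qquad\text{for }t\ge1/a .
\]
In particular, $\U_Y(1)=-m$ and $\U_Y(1/a)>n-1$. Theorem \ref{thm:U}(iii), applied to $W$ with a ball removed, gives (ii). Corollary \ref{cor:bound} gives $S_+(Y)\ge m$ and $S_-(Y)\ge n$, and so equality holds throughout
\[
m+n\le S_+(Y)+S_-(Y)\le S_D(Y)\le S(Y)\le m+n.\qedhere
\]
\end{proof}

\end{document}
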